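# Beating $d^{1/8}$ for the $2\to4$ norm and $n^{1/3}$ for sparse PCA

Claude

*Autonomous unpublished manuscript*

## Abstract

We improve the best known polynomial-time approximation factors for two worst-case problems. We approximate the $2\to4$ norm of an arbitrary $n\times d$ matrix within $O(d^{1/16+\varepsilon})$, improving the factor $d^{1/8}$ of Hopkins and Tiegel (2026). More generally, we halve their exponent, up to $\varepsilon$, for the $2\to q$ norm with any even $q\ge4$. We approximate sparse PCA on an arbitrary $n\times n$ positive semidefinite matrix within $O(n^{2/7+\varepsilon})$, improving the factor $n^{1/3}$ of Chan, Papailiopoulos and Rubinstein (2016). Both papers asked whether their factors could be improved.

Our algorithms apply the dual-covariance method of Shen, Shen and Marron to covariance matrices that are reweighted by a sum-of-squares solution.

## 1. Introduction

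Throughout, $X$ is a nonzero real $n\times d$ matrix with rows $a_1,\dots,a_n$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\|\cdot\|$ for the operator norm.

### 1.1 The $2\to q$ norm

The norm $\|X\|_{2\to q}=\max_{|v|=1}\|Xv\|_q$, for $q>2$, measures how heavy-tailed a projection of the rows can be. Approximating it is closely tied to small-set expansion and quantum separability [BBH+], and to robust statistics [HT]. Under the Exponential Time Hypothesis it has no polynomial-time constant-factor approximation [BBH+].

The polynomial-time factors for even $q$ are as follows.

| Source | $q=4$ | Even $q\ge4$ |
|---|---|---|
| Spectral bound (see [HT]) | $d^{1/4}$ | $d^{1/4}$ |
| Guth, Maldague and Urschel [GMU] | $n^{1/12}$ | $n^{(q-2)/(2q(q-1))}$ |
| [GMU] with sparsification (see [HT]) | $d^{1/6}$ | $d^{(q-2)/(4(q-1))}$ |
| Hopkins and Tiegel [HT] | $d^{1/8}$ | $d^{(q-2)/(4q)}$ |
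| **This paper**, in terms of $d$ | $d^{1/16+\varepsilon}$ | $d^{(q-2)/(8q)+\varepsilon}$ |
| **This paper**, in terms of $n$ | $n^{1/32+\varepsilon}$ | $n^{(q-2)/(4q^2)+\varepsilon}$ |

Hopkins and Tiegel show that their factor is the best possible for their approach, and ask whether it can be improved. We show that it can.

**Theorem 1.** Fix an even $q\ge4$ and $\varepsilon\in(0,1)$. A deterministic polynomial-time algorithm, given $X$, outputs a unit vector $u$ and a number $U$ such that
$$
\|Xu\|_q\le \|X\|_{2\to q}\le U\le O_{q,\varepsilon}\!\Big(d^{\varepsilon}\min\{d,n^{2/q}\}^{\frac{q-2}{8q}}\Big)\,\|Xu\|_q .
$$
Here $U^q$ is the value of the standard sum-of-squares relaxation on the sphere, at degree $O_q(\varepsilon^{-2})$.

The last row of the table follows by restricting to the row space, so that $d\le n$.

Theorem 1 also improves a result of Barak, Kelner and Steurer [BKS]. They consider a $d$-dimensional subspace that is promised to nearly contain a sparse Boolean vector, and find a vector whose normalized fourth moment is within $O(d^{1/3})$ of that vector's. Applied to an orthonormal basis of the subspace, Theorem 1 loses only $O(d^{1/4+\varepsilon})$ and needs no promise.

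Since the upper bound $U$ comes from a convex relaxation, it can be used in robust estimation.

**Corollary 2.** Fix $q,\varepsilon$ as above. Suppose $b_1,\dots,b_n\in\mathbb R^d$ have mean $\mu$ and satisfy $\frac1n\sum_i\langle b_i-\mu,u\rangle^q\le1$ for all unit $u$. An adversary replaces at most $\eta n$ of the points, where $\eta\le1/128$. From the corrupted points one can compute, in polynomial time, an estimate $\hat\mu$ with
$$|\hat\mu-\mu|=O_{q,\varepsilon}\big(\eta^{1-1/q}\,d^{(q-2)/(8q)+\varepsilon}\big).$$

The corresponding bound in [HT] has the factor $d^{(q-2)/(4q)}$.

### 1.2 Sparse PCA

Given a positive semidefinite $A\in\mathbb R^{n\times n}$ and $1\le k\le n$, let
$$\lambda_k(A)=\max\{x^TAx:\ |x|=1,\ x\text{ has at most }k\text{ nonzero entries}\}.$$
Chan, Papailiopoulos and Rubinstein [CPR] gave the approximation factor $\min\{\sqrt k,n/k\}\le n^{1/3}$. They asked whether it can be improved, as the analogous factor for Densest $k$-Subgraph had been. Del Pia and Zhou [DZ] recorded it as still the best known in 2025.

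**Theorem 3.** Fix $\varepsilon\in(0,1)$. A deterministic algorithm running in time $n^{O(1/\varepsilon)}$ outputs a $k$-sparse unit vector $x$ with
$$
\lambda_k(A)\le \min\Big\{\sqrt k,\ \frac nk,\ O_\varepsilon\big(n^{\varepsilon}(nk)^{1/6}\big)\Big\}\;x^TAx .
$$
In particular, the factor is $O_\varepsilon(n^{2/7+\varepsilon})$ for every $k$.

Other recent work gives guarantees of different kinds: additive error for matrix norms [ABH], a $(1+\varepsilon)$ factor in subexponential time [JWX], and sparse PCA with an enlarged support [IP].

We do not claim that our exponents are optimal. The stronger question in [HT], whether a factor $d^{\varepsilon}$ is achievable in polynomial time, remains open.

### 1.3 Ideas and credit

Shen, Shen and Marron [SSM] study the following estimator, written in our notation, where the rows of $X$ are variables. Take the top eigenvector $u$ of the *dual* covariance matrix $\sum_i a_ia_i^T$, form $Xu$, and discard its small entries. They prove consistency in a spiked Gaussian model. Mapping the thresholded vector back by $X^T$ completes one round of the iteration of Shen and Huang [SH].

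We use both halves of this procedure on worst-case inputs.

- Our main candidate solutions are top eigenvectors of *reweighted* dual covariance matrices $\sum_i c_ia_ia_i^T$. The weights come from conditioning a sum-of-squares solution.
- We analyze the vector $z$ obtained by suppressing the small entries of the relaxed solution and mapping back by $X^T$. For the $2\to q$ norm, the map $y\mapsto y^{q-1}$ replaces thresholding.

Rounding by conditioning goes back to [BRS], among others. From [BKS] we take the use of rows as candidates and the Cauchy–Schwarz comparison between the objective and the overlap of two independent solutions. Eigenvectors of contractions of the moment tensor are also used in [HT]. The new ingredient is a dimension-free bound on high overlap moments (Lemma 4), which we combine with the log-convexity of those moments (Lemma 5).

Here is an informal outline for $q=4$. Suppose every candidate $u$ has $\|Xu\|_4^4\le1$, while the relaxation has value $F$. Let $\omega$ be the inner product of two independent copies of $z$, scaled to unit length, and suppose $z$ is isotropic.

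The second moment of $\omega$ is then $1/d$, and its fourth moment is at least $F^2/d^2$. By log-convexity, each further pair of powers multiplies the moment by at least $F^2/d$. On the other hand, Lemma 4 bounds the $t$-th moment by about $F^{-t}$. For large $t$ this forces $F^2/d\lesssim F^{-2}$, that is, $F^{1/4}\lesssim d^{1/16}$.

## 2. Preliminaries

A *pseudo-expectation* of even degree $D$ is a linear functional $\tilde{\mathbb E}$ on real polynomials of degree at most $D$, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le D/2$. It *satisfies* a constraint $c=0$ if $\tilde{\mathbb E}[cp]=0$ whenever $\deg c+\deg p\le D$.

For constant $D$, optimizing over such functionals is a semidefinite program of polynomial size. As is customary, we treat semidefinite programming and eigendecomposition as exact. Our proofs need the value of the semidefinite solution to be optimal only up to a constant factor.

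If $\tilde{\mathbb E}g^2>0$, the *reweighting*
$$\tilde{\mathbb E}_g[p]=\tilde{\mathbb E}[g^2p]/\tilde{\mathbb E}[g^2]$$
is a pseudo-expectation of degree $D-2\deg g$ that satisfies the same constraints. We use two standard facts.

**Hölder's inequality.** For even $q\ge2$ and polynomials $p_i,r_i$ of degree at most $D/q$,
$$
\tilde{\mathbb E}\sum_i p_i^{q-1}r_i\le\Big(\tilde{\mathbb E}\sum_ip_i^q\Big)^{1-1/q}\Big(\tilde{\mathbb E}\sum_ir_i^q\Big)^{1/q}. \tag{1}
$$
Indeed, the binary form $(q-1)x^q+y^q-qx^{q-1}y$ is nonnegative, hence a sum of squares. Substitute $x=\lambda p_i$ and $y=r_i$, sum over $i$, and optimize over $\lambda>0$. The case $q=2$ is Cauchy–Schwarz. As usual, (1) implies the triangle inequality for $(\tilde{\mathbb E}\sum_ip_i^q)^{1/q}$.

**Log-convexity.** If a nonnegative sequence satisfies $m_j^2\le m_{j-1}m_{j+1}$, then for $a\le b\le c$ with $a<c$,
$$
m_b\le m_a^{(c-b)/(c-a)}\,m_c^{(b-a)/(c-a)}, \tag{2}
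$$
with the convention $0^0=1$. By Cauchy–Schwarz, this applies to $m_j=\tilde{\mathbb E}p^{2j}$ within the available degree.

## 3. Two lemmas on overlaps

For a vector $z$ of $d$ polynomials, define
$$N_j(z)=\big|\tilde{\mathbb E}\,z^{\otimes j}\big|^2 .$$
For a genuine distribution, this is the $j$-th moment of the overlap $\langle z,z'\rangle$ of two independent copies.

**Lemma 4.** Let $p_i,r_i$, for $i\le n$, be polynomials of degree at most $\Delta$. Let $\tilde{\mathbb E}$ have degree at least $2(t+1)\Delta$, and put
$$z=\sum_ip_ir_i\,a_i,\qquad \rho=\sum_ir_i^2 .$$
Let $\mathcal G$ be the set of products $g$ of fewer than $t$ of the $p_i$ for which $\tilde{\mathbb E}g^2>0$. Repeated factors and the empty product are allowed. Suppose that for every $g\in\mathcal G$ the reweighted dual covariance matrix
$$M_g=\sum_i\tilde{\mathbb E}_g[p_i^2]\;a_ia_i^T$$
satisfies $\|M_g\|\le\kappa$. Then
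$$N_t(z)\le\kappa^t\,\tilde{\mathbb E}\rho^t .$$

*Proof.* We prove the following by induction on $j=0,\dots,t$. If $g$ is a product of $t-j$ of the $p_i$, and $h$ is a product of $t-j$ of the $r_i$, then
$$
\big|\tilde{\mathbb E}[gh\,z^{\otimes j}]\big|^2\le\kappa^j\,\tilde{\mathbb E}[g^2]\;\tilde{\mathbb E}[h^2\rho^j]. \tag{3}
$$
The case $j=t$ is the lemma, and the case $j=0$ is Cauchy–Schwarz.

Let $j\ge1$. Expanding the first tensor factor gives
$$
\tilde{\mathbb E}[gh\,z^{\otimes j}]=\sum_ia_i\otimes W_i,\qquad W_i=\tilde{\mathbb E}\big[(gp_i)(hr_i)\,z^{\otimes(j-1)}\big].
$$
Put $c_i=\tilde{\mathbb E}[g^2p_i^2]\ge0$. By induction,
$$
|W_i|^2\le\kappa^{j-1}c_i\,\tilde{\mathbb E}[h^2r_i^2\rho^{j-1}]. \tag{4}
$$
In particular, $W_i=0$ whenever $c_i=0$.

If $\tilde{\mathbb E}g^2=0$, then Cauchy–Schwarz for $g$ and $gp_i^2$ gives $c_i=0$ for all $i$, and (3) holds. Otherwise $g\in\mathcal G$.

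Using only the indices with $c_i>0$, let $B$ be the matrix with columns $\sqrt{c_i}\,a_i$, and let $B'$ be the matrix with rows $W_i/\sqrt{c_i}$. Then $\sum_ia_i\otimes W_i=BB'$ and $BB^T=\tilde{\mathbb E}[g^2]M_g$. Hence
$$
\Big|\sum_ia_i\otimes W_i\Big|^2\le\|B\|^2|B'|^2\le\kappa\,\tilde{\mathbb E}[g^2]\sum_{i:\,c_i>0}\frac{|W_i|^2}{c_i}.
$$
Inserting (4) and using $\sum_ir_i^2=\rho$ proves (3). ∎

The next lemma converts a bound on $N_t$ into a bound on a $q$-th moment. We first select a subspace on which the covariance of $z$ is well spread.

**The heaviest band.** Let $C=\tilde{\mathbb E}zz^T\succeq0$, and put
$$S=\operatorname{tr}C=\tilde{\mathbb E}|z|^2,\qquad\Lambda=\lfloor\log_2d\rfloor+1.$$
Order an orthonormal eigenbasis of $C$ by decreasing eigenvalue. Split it into the $\Lambda$ blocks with indices in $[2^\ell,2^{\ell+1})$. Let $P$ be the orthogonal projector onto a block whose eigenvalues have the largest sum, and let $R$ be its rank. We call $P$ the *heaviest band* of $z$.

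The $j$-th eigenvalue of $C$ is at most $S/j$, and block $\ell$ has at most $2^\ell$ elements. So every eigenvalue in the band is at most $S/R$. Therefore
$$
\tilde{\mathbb E}|Pz|^2\ge S/\Lambda,\qquad N_2(Pz)=|PCP|^2\le S^2/R. \tag{5}
$$

**Lemma 5.** Let $q,t$ be even with $4\le q<t$, and put $\sigma=(q-2)/(t-2)$. Suppose $\tilde{\mathbb E}$ has degree at least $t\deg z$ and $N_t(z)\le\beta^t$. Let $P$ be the heaviest band of $z$, and put
$$H=\sum_{i,j}\langle a_j,Pa_i\rangle^q.$$
Then
$$
\Big(\tilde{\mathbb E}\sum_i\langle a_i,Pz\rangle^q\Big)^2\le d^{\sigma}\,\frac HR\,S^{2-2\sigma}\beta^{\,q-2+2\sigma}.
$$

*Proof.* Let $w=Pz$ and $T=\sum_i(Pa_i)^{\otimes q}$. Then $|T|^2=H$, and the left side equals
$$\langle T,\tilde{\mathbb E}w^{\otimes q}\rangle^2\le H\,N_q(w).$$

Let $w'$ be $w$ written in a second copy of the variables. Then $N_j(w)=(\tilde{\mathbb E}\otimes\tilde{\mathbb E})\langle w,w'\rangle^j$. If $\tilde{\mathbb E}$ has degree $D$, the product functional is nonnegative on squares of polynomials of degree at most $D/2$ in each copy. This holds because its moment matrix is a Kronecker product of positive semidefinite matrices.

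Cauchy–Schwarz for $\langle w,w'\rangle^{j-1}$ and $\langle w,w'\rangle^{j+1}$ therefore gives
$$N_{2j}(w)^2\le N_{2j-2}(w)\,N_{2j+2}(w)\qquad(2\le 2j\le t-2).$$
Also $N_t(w)\le N_t(z)$, since $P^{\otimes t}$ is a contraction. By (2) and (5),
$$N_q(w)\le N_2(w)^{1-\sigma}N_t(w)^{\sigma}\le(S^2/R)^{1-\sigma}\beta^{t\sigma}.$$
Finally, $R^\sigma\le d^\sigma$ and $t\sigma=q-2+2\sigma$. ∎

## 4. The $2\to q$ norm: proof of Theorem 1

Write
$$y_i=\langle a_i,v\rangle,\qquad f(v)=\sum_iy_i^q,\qquad \mathrm{OPT}=\max_{|v|=1}f(v).$$
For even $D\ge q$, let $F_D$ be the maximum of $\tilde{\mathbb E}f$ over pseudo-expectations of degree $D$ that satisfy $|v|^2=1$. Then $F_D$ is nonincreasing in $D$, and $F_D\ge\mathrm{OPT}$.

Suppose $M=\sum_j\lambda_ju_ju_j^T$ with $\lambda_j\ge0$ and unit vectors $u_j$. The triangle inequality in $\ell_{q/2}$ gives
$$
\sum_i(a_i^TMa_i)^{q/2}\le(\operatorname{tr}M)^{q/2}\max_jf(u_j). \tag{6}
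$$

For any vector $a$, the polynomial $|a|^2|v|^2-\langle a,v\rangle^2$ is a sum of squares. Hence so is $|a|^q|v|^q-\langle a,v\rangle^q$, and therefore
$$\tilde{\mathbb E}\langle a,v\rangle^q\le|a|^q. \tag{7}$$
Combining (7) with (6) for $M=I$ gives the crude bound $F_D\le d^{q/2}\,\mathrm{OPT}$.

### The algorithm

Let $t$ be the least even integer with $t\ge q/\varepsilon$, so that $t>q$. Put $K=d^{q/(2t)}$.

1. Compute $F_{qt},F_{2qt},\dots,F_{(t+1)qt}$. By the crude bound, the product of the $t$ consecutive ratios is at most $K^t$. So we can choose $D\in\{2qt,3qt,\dots,(t+1)qt\}$ with
$$F_{D-qt}\le KF_D. \tag{8}$$
Let $F=F_D$, and let $\tilde{\mathbb E}$ attain it.

2. Put $p_i=y_i^{q/2-1}$ and $r_i=y_i^{q/2}$. In the notation of Lemma 4,
$$z=\sum_iy_i^{q-1}a_i,\qquad\rho=f.$$
Compute the heaviest band $P$ of $z$.

3. List the following unit vectors as candidates:
   - (a) for every $g\in\mathcal G$, a top eigenvector of $M_g=\sum_i\tilde{\mathbb E}_g[y_i^{q-2}]a_ia_i^T$;
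   - (b) for every $g\in\mathcal G$, an orthonormal eigenbasis of $\tilde{\mathbb E}_g\,vv^T$;
   - (c) an orthonormal basis of the range of $P$;
   - (d) the vectors $Pa_i/|Pa_i|$, for $Pa_i\ne0$.

4. Output the candidate $u$ with the largest $f(u)$, and $U=F_{(t+1)qt}^{1/q}$.

Since $|\mathcal G|\le tn^t$, the running time is polynomial.

### Analysis

The list contains a basis, so the best candidate has positive value. Rescaling $X$ does not change the candidates, so assume that this value is $1$. Then $F\ge\mathrm{OPT}\ge1$ and $U\le F^{1/q}$. It remains to bound $F$. The degree $D\ge2qt$ suffices for Lemmas 4 and 5 and for every use of (1) below.

**Step 1: the reweighted dual covariance matrices are small.** Put $\theta=2/(q-2)$. Fix $g\in\mathcal G$, and let $u$ be the listed top eigenvector of $M_g$. By (2),
$$\tilde{\mathbb E}_gy_i^{q-2}\le(\tilde{\mathbb E}_gy_i^2)^{\theta}(\tilde{\mathbb E}_gy_i^q)^{1-\theta}.$$
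Since $\frac{2\theta}q+(1-\theta)+\frac2q=1$, the ordinary Hölder inequality gives
$$
\|M_g\|=\sum_i\tilde{\mathbb E}_g[y_i^{q-2}]\langle a_i,u\rangle^2
\le\Big(\sum_i(\tilde{\mathbb E}_gy_i^2)^{q/2}\Big)^{2\theta/q}\,(\tilde{\mathbb E}_gf)^{1-\theta}\,f(u)^{2/q}.
$$

We bound the three factors.

- The matrix $\tilde{\mathbb E}_gvv^T$ is positive semidefinite with trace $1$. By (6) and the candidates (b), the first factor is at most $1$.
- The functional $\tilde{\mathbb E}_g$ has degree at least $D-qt$. By (8), $\tilde{\mathbb E}_gf\le KF$.
- We have $f(u)\le1$ by (a).

Thus $\|M_g\|\le(KF)^{1-\theta}$.

**Step 2: the high overlap moment is small.** For $j<t$, the polynomial $f^j$ is a sum of squares $h^2$ with $\deg h\le q(t-1)/2$. Each such square satisfies
$$\tilde{\mathbb E}[h^2f]\le KF\,\tilde{\mathbb E}h^2.$$
If $\tilde{\mathbb E}h^2>0$, this follows from (8). Otherwise it follows from Cauchy–Schwarz for $h$ and $hf$.

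Hence $\tilde{\mathbb E}f^t\le(KF)^t$, and Lemma 4 gives
$$N_t(z)\le\beta^t,\qquad\text{where }\beta=(KF)^{2-\theta}. \tag{9}$$

**Step 3: the band has a large $q$-th moment.** We have $\langle z,v\rangle=f$, so Cauchy–Schwarz gives
$$S=\tilde{\mathbb E}|z|^2\ge F^2. \tag{10}$$
We also have $|Pz|^2=\sum_iy_i^{q-1}\langle a_i,Pz\rangle$. By (5) and (1),
$$
\frac S\Lambda\le F^{1-1/q}\Big(\tilde{\mathbb E}\sum_i\langle a_i,Pz\rangle^q\Big)^{1/q}. \tag{11}
$$

**Step 4: $H/R$ is small.** By the candidates (d),
$$H=\sum_if(Pa_i)\le\sum_i|Pa_i|^q.$$
By (6) with $M=P$ and the candidates (c), the last sum is at most $R^{q/2}$. It is also at most $n$, because for $u=Pa_i/|Pa_i|$ we have $|Pa_i|^q=\langle a_i,u\rangle^q\le f(u)\le1$.

Put $m=\min\{d,n^{2/q}\}$. Since $R\le d$,
$$
\frac HR\le\min\Big\{R^{q/2-1},\frac nR\Big\}\le m^{q/2-1}. \tag{12}
$$

**Step 5: conclusion.** Raise (11) to the power $2q$. Lemma 5, with (9) and (12), gives
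$$
\frac{S^{2q-2+2\sigma}}{F^{2q-2}}\le\Lambda^{2q}\,d^\sigma\, m^{q/2-1}\,(KF)^{(2-\theta)(q-2+2\sigma)}.
$$
By (10), the left side is at least $F^{2q-2+4\sigma}$. On the right side, $KF\ge1$ and
$$(2-\theta)(q-2+2\sigma)\le2q-6+4\sigma\le2q.$$
So the last factor is at most $K^{2q}F^{2q-6+4\sigma}$. Cancelling powers of $F$ yields
$$F^4\le(\Lambda K)^{2q}\,d^\sigma\, m^{q/2-1}.$$

Take $4q$-th roots. We have $K^{1/2}=d^{q/(4t)}$ and $\sigma/(4q)\le q/(4t)$, so
$$
U\le F^{1/q}\le\Lambda^{1/2}\,d^{q/(2t)}\,m^{(q-2)/(8q)}.
$$
Since $q/(2t)\le\varepsilon/2$ and $\Lambda^{1/2}=O_\varepsilon(d^{\varepsilon/2})$, Theorem 1 follows. ∎

## 5. Sparse PCA: proof of Theorem 3

Assume $A\ne0$, and factor $A=XX^T$ with $d\le n$. For a unit vector $u\in\mathbb R^d$, let $\tau(u)$ be the sum of the $k$ largest numbers among the $\langle a_i,u\rangle^2$.

If $\tau(u)>0$, keep the corresponding $k$ entries of $Xu$, set the others to zero, and normalize. This is the thresholding step of [SSM], with the threshold chosen to keep $k$ entries. The resulting $k$-sparse unit vector $x(u)$ satisfies
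$$
x(u)^TA\,x(u)=|X^Tx(u)|^2\ge\langle x(u),Xu\rangle^2=\tau(u). \tag{13}
$$

### The algorithm

Let $t$ be the least even integer with $t\ge\max\{6,\,2+1/\varepsilon\}$.

1. Use variables $s,x\in\mathbb R^n$ with the constraints
$$s_i^2=s_i,\qquad\sum_is_i=k,\qquad|x|^2=1.$$
Put $p_i=s_i$ and $r_i=x_i$, so that $z=\sum_is_ix_ia_i$ and $\rho=|x|^2$. Find a pseudo-expectation of degree $2t+2$ that satisfies the constraints and maximizes $S=\tilde{\mathbb E}|z|^2$. An optimal sparse vector gives a feasible point, so $S\ge\lambda_k(A)$.

2. Compute the heaviest band $P$ of $z$. List the following unit vectors as candidates:
   - (a) for every $g\in\mathcal G$, a top eigenvector of $M_g=\sum_i\tilde{\mathbb E}_g[s_i]a_ia_i^T$;
   - (b) a top eigenvector of $X^TX$;
   - (c) the normalizations of all nonzero $a_i$ and $Pa_i$.

3. Output $x(u)$ for the candidate $u$ with the largest $\tau(u)$.

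The running time is $n^{O(t)}$.

### Analysis

Rescale so that the largest candidate value of $\tau$ is $1$. By (13), the output has value at least $1$, and $S\ge\lambda_k(A)\ge1$. It suffices to bound $\lambda_k(A)$.

**Step 1: the two bounds of [CPR].** For the candidate $u$ in (b),
$$
\lambda_k(A)\le\|X^TX\|=\sum_i\langle a_i,u\rangle^2\le\frac nk\,\tau(u)\le\frac nk. \tag{14}
$$
By (c), we have $|a_i|\le1$ for all $i$. Also $\sum_{j\in I}\langle a_i,a_j\rangle^2\le|a_i|^2\le1$ for every set $I$ of size $k$. So every $k\times k$ principal submatrix of $A$ has Frobenius norm at most $\sqrt k$, and $\lambda_k(A)\le\sqrt k$.

If $k\le\sqrt n$, then $\sqrt k\le(nk)^{1/6}$, and all three claimed bounds hold. For Steps 2–5, assume $k\ge\sqrt n$.

**Step 2: the high overlap moment is small.** For $g\in\mathcal G$, the weights $\tilde{\mathbb E}_gs_i$ lie in $[0,1]$ and sum to $k$. Hence $u^TM_gu\le\tau(u)$ for every unit $u$, and (a) gives $\|M_g\|\le1$. Since $\tilde{\mathbb E}\rho^t=1$, Lemma 4 gives $N_t(z)\le1$.

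**Step 3: the band has a large fourth moment.** Put $w_i=\langle a_i,Pz\rangle$. By (5) and two applications of Cauchy–Schwarz,
$$
\frac S\Lambda\le\tilde{\mathbb E}\sum_ix_i\,(s_iw_i)\le\Big(\tilde{\mathbb E}\sum_is_i^2w_i^2\Big)^{1/2}\le\Big(k\,\tilde{\mathbb E}\sum_iw_i^4\Big)^{1/4}. \tag{15}
$$

**Step 4: $H/R$ is small.** Let $u$ be a candidate. The $k$ largest numbers $\langle a_j,u\rangle^2$ sum to at most $1$, and each of the others is at most $1/k$. Thus
$$\sum_j\langle a_j,u\rangle^4\le1+n/k^2\le2.$$
Apply this to $u=Pa_i/|Pa_i|$. Using $|Pa_i|\le1$ and (14), we get
$$
H=\sum_{i,j}\langle a_j,Pa_i\rangle^4\le2\sum_i|Pa_i|^4\le2\operatorname{tr}(PX^TX)\le\frac{2Rn}k. \tag{16}
$$

**Step 5: conclusion.** Apply Lemma 5 with $q=4$, $\beta=1$ and $\sigma=2/(t-2)\le2\varepsilon$. By (15), (16) and $S\ge1$,
$$
\frac{S^8}{\Lambda^8k^2}\le n^\sigma\cdot\frac{2n}k\cdot S^2 .
$$
Therefore
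$$\lambda_k(A)\le S\le(2\Lambda^8n^{\sigma})^{1/6}(nk)^{1/6}=O_\varepsilon\big(n^\varepsilon(nk)^{1/6}\big).$$

Finally, for every $k$,
$$
\min\{n/k,\ (nk)^{1/6}\}\le(n/k)^{1/7}\big((nk)^{1/6}\big)^{6/7}=n^{2/7}.
$$
This proves Theorem 3. ∎

## 6. Robust mean estimation: proof of Corollary 2

We use the standard filtering method (see [DK]), with scores supplied by the relaxation. Let $D=(t+1)qt$, with $t$ as in Section 4. Theorem 1, applied to the rows $n^{-1/q}(b_i-\mu)$, gives a known number $\Gamma\ge1$ with $\Gamma=O_{q,\varepsilon}(d^{(q-2)/(8q)+\varepsilon})$ such that
$$
\frac1n\sum_i\tilde{\mathbb E}\langle b_i-\mu,v\rangle^q\le\Gamma^q \tag{17}
$$
for every pseudo-expectation of degree $D$ on the sphere.

**The algorithm.** Let $b_i'$ be the observed points. Start with weights $w_i=1/n$, and repeat the following steps.

1. Let $\mu_w=\sum_iw_ib_i'/\sum_iw_i$.
2. Find a pseudo-expectation of degree $D$ on the sphere that maximizes $V=\sum_iw_i\xi_i$, where $\xi_i=\tilde{\mathbb E}\langle b'_i-\mu_w,v\rangle^q\ge0$.
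3. If $V^{1/q}\le4\Gamma$, output $\mu_w$. Otherwise multiply each $w_i$ by $1-\xi_i/\max_{j:\,w_j>0}\xi_j$.

**Analysis.** Let $G$ be the set of uncorrupted indices. We maintain the invariant that the total weight removed from $G$ is at most the total weight removed from its complement. The invariant implies $\sum_{i\in G}w_i\ge1-2\eta\ge1/2$.

Write $\mu_w-\mu=\delta u$ with $\delta\ge0$ and $|u|=1$. We have $\sum_iw_i(b_i'-\mu_w)=0$ and $\sum_i(b_i-\mu)=0$. Together these give
$$
\delta\sum_{i\in G}w_i=\sum_{i\notin G}w_i\langle b_i'-\mu_w,u\rangle-\sum_i\Big(\frac1n-w_i\mathbf 1_{i\in G}\Big)\langle b_i-\mu,u\rangle .
$$
The weights in the two sums total at most $\eta$ and $2\eta$, respectively. The point mass at $u$ is feasible in step 2, so $\sum_iw_i\langle b_i'-\mu_w,u\rangle^q\le V$. Hölder's inequality and the moment hypothesis now give
$$
\delta\le4\eta^{1-1/q}\,(1+V^{1/q}). \tag{18}
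$$

Suppose $V^{1/q}>4\Gamma$. Since $\eta^{1-1/q}\le1/32$, (18) gives $\delta\le V^{1/q}/4$. By the triangle inequality, (17) and (7),
$$\sum_{i\in G}w_i\xi_i\le(\Gamma+\delta)^q\le V/2.$$
The update removes weight in proportion to $w_i\xi_i$, so it preserves the invariant. It also sets at least one positive weight to zero.

The algorithm therefore stops within $n$ rounds. At that point, (18) gives $\delta\le20\,\Gamma\,\eta^{1-1/q}$. ∎
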